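\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rec}[thm]{Recollection}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Ss}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Fil}{\mathrm{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\tqed}{\hfill$\triangleleft$}

\title{Sublinear Torsion in the Stable Stems without Nilpotence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Burklund deduced from the nilpotence theorem that the $p$-torsion exponent of the
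$n$-th stable stem is $o(n)$. We give a short proof which uses neither the nilpotence
theorem nor any of its consequences. Classes of high Adams--Novikov filtration do not
have to be shown to vanish: it is enough that the Euler characteristic of one finite
complex kills them all. The argument is effective, and a more economical choice of
complex improves the bound to $O(n^{2/3})$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For $n>0$ the stable stem $\pi_n\Ss$ is a finite group, so at each prime $p$ one can
ask for the growth rate of
\[ \tors_p(\pi_n\Ss) := \min\{\,k \geq 0 \mid p^k\cdot\pi_n\Ss_{(p)}=0\,\}. \]
The image of $J$ makes this at least $\log_p(n)-O(1)$ for infinitely many $n$.
This note concerns upper bounds.

\subsection{Torsion bounds}\

The vanishing lines of Adams \cite{Ada66} and Liulevicius \cite{Liu63} in the
classical Adams spectral sequence give
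\[ \tors_p(\pi_n\Ss)\leq \frac{n}{2p-2}+O(1). \]
The slope was lowered by Davis and Mahowald \cite{DM89}, by Gonz\'alez \cite{Gon00},
and by Burklund \cite[Appendix B]{BHS}. Burklund then showed that it can be taken to
be zero.

\begin{thm}[{Burklund \cite[Theorem 1.1]{Bur22}}]\label{thm:main}
For every prime $p$ we have $\tors_p(\pi_n\Ss)=o(n)$.
\end{thm}

His proof, which is the only one we know of, has two inputs. The first is that
multiplication by a small power of $p$ raises Adams--Novikov filtration. The second,
which carries the difficulty, is that $\pi_n\Ss$ vanishes above filtration $o(n)$.
This is a strong form, due to Hopkins and Smith, of the nilpotence theorem of
\cite{DHS88}; see \cite{Mat18}.

We keep the first input and do without the second. For any $\delta>0$, an idempotent
applied to a smash power of a skeleton of $\BP$ produces a finite complex $Y\neq0$
with even cells and an Adams--Novikov vanishing line of slope at most $\delta$. A class
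in $\pi_n\Ss$ of filtration above $\delta n+O(1)$ then dies in $Y\otimes Y^\vee$.
Since the composite
\[ \Ss\longrightarrow Y\otimes Y^\vee\longrightarrow\Ss \]
is multiplication by the number of cells of $Y$, that number kills the class. The cost
to the torsion exponent is a constant independent of $n$.

Section~\ref{sec:main} contains the whole proof. It assumes only textbook facts about
$\BP$, the Steenrod algebra and Young symmetrizers. It also recovers the sharper
formulation \cite[Theorem 2.4]{Bur22}, with the same constants
(Remark~\ref{rmk:precise}).

The route through nilpotence supplies no explicit rate, whereas every step of ours is
explicit. In Section~\ref{sec:power}, which is not needed for
Theorem~\ref{thm:main}, we replace the skeleton of $\BP$ by a projective space and
obtain the following bound. To our knowledge it is the first to save a power of $n$.

\begin{thm}\label{thm:power}
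For every prime $p$ we have $\tors_p(\pi_n\Ss)=O(n^{2/3})$.
\end{thm}

\subsection{Earlier work}\

The individual tools are not new. Proposition~\ref{prop:raise} is Burklund's first
input \cite[Proposition 2.5]{Bur22} together with his count. We reprove it using an
Adams operation in place of the moduli of formal groups.
Proposition~\ref{prop:line} is a $\BP$-version of the classical vanishing line for
modules which are free over a sub-Hopf algebra; see \cite{Ada66,MW81}.

Finite complexes with such free cohomology were first built by Mitchell \cite{Mit85}.
The idempotent in Lemma~\ref{lem:smith}, and the way it produces freeness, are due to
Jeff Smith; see \cite[Appendix C]{Rav92}, and also \cite{HS98,PS94}. Hopkins and
Ravenel apply this construction to projective spaces in their proof of the smash
product theorem \cite[Chapter 8]{Rav92}.

In that proof, and in \cite{HPS99}, a vanishing line is carried from one finite
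complex to others by the thick subcategory theorem, which rests on nilpotence. Our
contribution is the observation that for torsion exponents a trace can do this job.
It is modelled on the transfer argument which shows that the order of a finite group
kills its higher cohomology.

\subsection{Conventions}\

From now on all spectra are $p$-local, $\otimes$ is the smash product, $Y^\vee$ is the
Spanier--Whitehead dual, and $\HH^*$ is mod $p$ cohomology. Modules are graded and
bounded below. A spectrum is \emph{$a$-connective} if its homotopy vanishes in degrees
below $a$. It is \emph{even} if it is bounded below and its $\Z_{(p)}$-homology is
finitely generated and free in each degree and zero in odd degrees. The \emph{rank} of
a finite even spectrum $Y$ is $\dim\HH^*Y$. We write $v_p$ for the $p$-adic valuation
and set
\[
(\kappa,\epsilon):=\Bigl(\frac54,\ 2\Bigr)\ \text{ for } p=2,
\qquad
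(\kappa,\epsilon):=\Bigl(\frac{p}{2(p-1)^2},\ 1\Bigr)\ \text{ for $p$ odd}.
\]

\section{An Euler characteristic bounds the torsion}\label{sec:main}

We obtain Theorem~\ref{thm:main} from a more precise statement,
Theorem~\ref{thm:precise}. We first list the standard facts that will be used.

\begin{rec}\label{rec:steenrod}
The cohomology of an even spectrum is a module over the cocommutative Hopf algebra
$\PP$, the quotient of the Steenrod algebra by the two-sided ideal generated by the
Bockstein. For every $N$ there is a finite-dimensional sub-Hopf algebra
$B\subseteq\PP$ which equals $\PP$ in degrees below $N$ \cite[\S8]{Mil58}, and $\PP$ is
free over $B$ \cite[Theorem 4.4]{MM65}. Summands and extensions of free $B$-modules
are free, and so is the tensor product of a free $B$-module with any $B$-module.
\tqed
\end{rec}

\begin{rec}\label{rec:bp}
The ring spectrum $\BP$ is even and $\HH^*\BP\cong\PP$ \cite{BP66}. If $X$ is even,
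its Atiyah--Hirzebruch spectral sequences collapse. Hence $\BP_*X$ is torsion-free and
lies in even degrees, and $\BP^*X\to\HH^*X$ is onto. For $\ell\in\Z_{(p)}^\times$ the
Adams operation $\psi^\ell\colon\BP\to\BP$ is a ring map which multiplies
$\pi_{2u}\BP$ by $\ell^u$; see \cite[Lemma 3]{GW}.
\tqed
\end{rec}

\begin{dfn}
Let $\phi\colon I\to\Ss$ be the fiber of the unit $\Ss\to\BP$. The
\emph{Adams--Novikov filtration} is the natural filtration
\[ \Fil^s\pi_nX:=\operatorname{im}\bigl(\pi_n(I^{\otimes s}\otimes X)\to\pi_nX\bigr). \]
The spectrum $\Sigma I$ is even and $2$-connective, so $\Fil^{n+1}\pi_n\Ss=0$.
\tqed
\end{dfn}

For the rest of this section, fix $N\geq2$ and a finite-dimensional sub-Hopf algebra
$B\subseteq\PP$ which equals $\PP$ in degrees below $N$.

\begin{thm}\label{thm:precise}\
\begin{enumerate}
\item There is a nonzero connective finite even spectrum $Y$ with $\HH^*Y$ free
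over $B$.
\item If $Y$ is any such spectrum and its homology lies in degrees $[0,D]$, then for
all $n\geq1$
\[ \tors_p(\pi_n\Ss)\leq \kappa\cdot\frac{n+D}{N-1}+v_p(\rank Y)+\log_p(n)+\epsilon. \]
\end{enumerate}
\end{thm}

It follows that $\limsup_n\tors_p(\pi_n\Ss)/n\leq\kappa/(N-1)$. Since $N$ is arbitrary,
this is Theorem~\ref{thm:main}. The proof of Theorem~\ref{thm:precise} combines three
independent statements.

\begin{prop}\label{prop:raise}
Let $n\geq1$ and $0\leq s\leq n$. Then $p^c\cdot\pi_n\Ss\subseteq\Fil^{s+1}\pi_n\Ss$
for some integer $0\leq c\leq\kappa s+\log_p(n)+\epsilon$.
\end{prop}

\begin{proof}
Take $\ell=3$ if $p=2$, and otherwise a positive primitive root modulo $p^2$. Since
$\psi^\ell$ preserves the unit, it induces a map of fibers $\theta\colon I\to I$ with
$\phi\theta=\phi$. Rationally $\pi_{*+1}\BP\to\pi_*I$ is onto, so $\theta$ multiplies
$\pi_{2u-1}I\otimes\Q$ by $\ell^u$.

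If $n+j$ is odd, then $\pi_n(\BP\otimes I^{\otimes j})=0$, and so
$\Fil^j\pi_n\Ss=\Fil^{j+1}\pi_n\Ss$. If $n+j=2u$, then
$\pi_n(\BP\otimes I^{\otimes j})$ is torsion-free, and the rational K\"unneth formula
shows that $\psi^\ell\otimes\theta^{\otimes j}$ acts on it by $\ell^u$. Thus for
$x\in\pi_n(I^{\otimes j})$ the class $\ell^ux-\theta^{\otimes j}x$ dies in
$\BP\otimes I^{\otimes j}$, and therefore lifts to $I^{\otimes(j+1)}$. Applying
$\phi^{\otimes j}$ gives
\[ (\ell^u-1)\cdot\Fil^j\pi_n\Ss\subseteq\Fil^{j+1}\pi_n\Ss. \]
So we may take $c=\sum v_p(\ell^u-1)$, summed over all $u$ with $n\leq2u\leq n+s$.

By the structure of $\Z_p^\times$, the number $v_p(\ell^u-1)$ counts the terms which
divide $2u$ in the list
\[
2,\ 4,\ 4,\ 8,\ 16,\ \dots\ \ (p=2),
\qquad
(2p-2),\ (2p-2)p,\ (2p-2)p^2,\ \dots\ \ (p\text{ odd}).
\]
A term $q$ divides at most $1+s/q$ integers in $[n,n+s]$, and it divides none if
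$q>2n$. The reciprocals of the terms sum to $\kappa$, and at most
$\log_p(n)+\epsilon$ terms are $\leq2n$. This gives the bound on $c$.
\end{proof}

\begin{prop}\label{prop:line}
Let $X$ be even and $a$-connective, with $\HH^*X$ free over $B$. Then
$\Fil^s\pi_nX=0$ whenever $n<a+s(N-1)$.
\end{prop}

\begin{proof}
We induct on $s$, the case $s=0$ being clear. Choose a minimal set of homogeneous
$\PP$-module generators of $\HH^*X$ and lift them to $\BP^*X$. There are finitely many
in each degree, so they define a map
\[ f\colon X\longrightarrow K:=\bigoplus_i\Sigma^{n_i}\BP \]
which is onto in cohomology. Its cofiber $Z$ has $\HH^*Z=\ker f^*$. This is free over
$B$, because $\HH^*K$ and $\HH^*X$ are. In degrees below $a+N$ only operations of
degree below $N$ are involved, so there $f^*$ agrees with a minimal free $B$-module
cover of $\HH^*X$, which is an isomorphism. Hence $Z$ is even and $(a+N)$-connective.

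The map $\phi\otimes K$ is null, since $K\to\BP\otimes K$ has a retraction. Therefore
$f\circ(\phi\otimes X)=(\phi\otimes K)\circ(I\otimes f)$ is null, and
$\phi\otimes X\colon I\otimes X\to X$ lifts to $\Sigma^{-1}Z$. Tensoring this lift with
$I^{\otimes(s-1)}$ shows that $\Fil^s\pi_nX$ lies in the image of
$\Fil^{s-1}\pi_{n+1}Z$. That group vanishes by induction, as
$n+1<(a+N)+(s-1)(N-1)$.
\end{proof}

\begin{lem}[after J.~Smith]\label{lem:smith}
Let $W$ be a finite even spectrum of rank $d\geq1$, and put $r=(p-1)\binom{d+1}{2}$.
Then $W^{\otimes r}$ has a summand $Y$ of rank $p^{\binom d2}$ with the following
property. If $C\subseteq\PP$ is a sub-Hopf algebra and $V'\subseteq\HH^*W$ is a nonzero
$C$-submodule, then $\HH^*Y$ is a summand of a finite iterated extension of $C$-modules
of the form $V'\otimes L$.
\end{lem}

\begin{proof}
Let $\lambda$ be the partition of $r$ with $d$ rows of lengths
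$\lambda_i=(p-1)(d+1-i)$. Its Young symmetrizer $c_\lambda\in\Z[\Sigma_r]$ satisfies
$c_\lambda^2=hc_\lambda$, where $h$ is the product of the hook lengths
\cite[4.12 and Lemma 4.26]{FH91}. A box with $l$ boxes below it has $(p-1)l+b$ boxes
to its right, for some $0\leq b\leq p-2$. Its hook length $pl+b+1$ is therefore prime
to $p$. So $e=c_\lambda/h$ is an idempotent in $\Z_{(p)}[\Sigma_r]$. Let $Y$ be the
summand of $W^{\otimes r}$ which it splits off.

Put $V=\HH^*W$, so that $\HH^*Y=V^{\otimes r}e$. No signs occur, as $V$ lies in even
degrees. For an $\F_p$-vector space $U$ of dimension $k$, the space $U^{\otimes r}e$ is
the reduction of the free $\Z_{(p)}$-module $(\Z_{(p)}^k)^{\otimes r}e$. It thus has
the same dimension as $(\Q^k)^{\otimes r}e$. By Weyl's formula
\cite[Theorem 6.3(1)]{FH91}, this is $0$ for $k<d$, while for $k=d$ it is
\[ \prod_{1\leq i<j\leq d}\frac{\lambda_i-\lambda_j+j-i}{j-i}=p^{\binom d2}. \]

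Now take $U=V/V'$. Since $U^{\otimes r}e=0$, the summand $V^{\otimes r}e$ of
$V^{\otimes r}$ lies in the kernel of $V^{\otimes r}\to U^{\otimes r}$, and so is a
summand of this kernel. The kernel is an iterated extension of the modules
$U^{\otimes i}\otimes V'\otimes V^{\otimes(r-1-i)}$ for $0\leq i<r$.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:precise})]
(1) Let $m$ be the top degree of $B$, and let $W$ be the $m$-skeleton of $\BP$ in a
cell structure with even cells. Then $\HH^*W=\PP/\PP^{>m}$ contains the free
$B$-module $V'=B$. Every $V'\otimes L$ is free, so the spectrum $Y$ of
Lemma~\ref{lem:smith} has $B$-free cohomology.

(2) The spectrum $X=Y\otimes Y^\vee$ is even and $(-D)$-connective, and
$\HH^*X=\HH^*Y\otimes\HH^*Y^\vee$ is free over $B$. The composite $\Ss\to X\to\Ss$ of
coevaluation and evaluation is multiplication by the Euler characteristic of $Y$, as
one sees in rational homology. Because $Y$ is even, this number is $\rank Y$.
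Proposition~\ref{prop:line} for $X$ now gives
\[ \rank Y\cdot\Fil^{s+1}\pi_n\Ss=0\qquad\text{whenever}\quad n+D<(s+1)(N-1). \]
The same equation holds for $s=n$, since $\Fil^{n+1}\pi_n\Ss=0$. Apply
Proposition~\ref{prop:raise} with $s=\min\bigl(n,\lfloor(n+D)/(N-1)\rfloor\bigr)$ to
see that $p^c\cdot\rank Y$ kills $\pi_n\Ss$.
\end{proof}

\begin{rmk}\label{rmk:precise}
Burklund states his bound in terms of $g(n)$, the largest $s$ such that
$\Fil^s\pi_k\Ss/\Fil^{s+1}\pi_k\Ss\neq0$ for some $k\leq n$. As $\Fil^{k+1}\pi_k\Ss=0$,
we have $g(n)\leq n$ and $\Fil^{g(n)+1}\pi_n\Ss=0$. Proposition~\ref{prop:raise} with
$s=g(n)$ gives
\[ \tors_p(\pi_n\Ss)\leq\kappa\,g(n)+\log_p(n)+\epsilon, \]
which is the inequality of \cite[Theorem 2.4]{Bur22}. Our argument does not bound
$g(n)$ itself, and does not need to.
\tqed
\end{rmk}

\section{A power saving}\label{sec:power}

The skeleton of $\BP$ used above has many cells. In this section we check that a
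projective space of dimension $N/2$ does the same job, and deduce
Theorem~\ref{thm:power}.

\begin{rec}
By \cite{Mil58}, the dual of $\PP$ is $\F_p[\xi_1,\xi_2,\dots]$, with
$|\xi_t|=2(p^t-1)$ and $\Delta\xi_t=\sum_i\xi_{t-i}^{p^i}\otimes\xi_i$. Here $\xi_0=1$,
and at $p=2$ our $\xi_t$ is the square of Milnor's. The coaction on the cohomology ring
$\F_p[x]/(x^{d+1})$ of $\CP^d$ is the ring map $x\mapsto\sum_{i\geq0}x^{p^i}\xi_i$.
For $k\geq1$ the quotient
\[ B_k^*=\F_p[\xi_1,\dots,\xi_k]/(\xi_1^{p^k},\xi_2^{p^{k-1}},\dots,\xi_k^p) \]
is dual to a sub-Hopf algebra $B_k$, which equals $\PP$ in degrees below $2(p-1)p^k$.
\tqed
\end{rec}

\begin{prop}\label{prop:cp}
Let $d=(p-1)p^k$, and let $Y$ be the spectrum which Lemma~\ref{lem:smith} associates
to $W=\Sigma^\infty\CP^d$. Then $M=\HH^*Y$ is free over $B_k$.
\end{prop}

\begin{proof}
For $1\leq t\leq k$ and $0\leq j\leq k+1-t$, let $B(t,j)$ be the dual of
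$B_k^*/(\xi_1,\dots,\xi_{t-1},\xi_t^{p^j})$. This is a sub-Hopf algebra, since $\xi_t$
is primitive modulo the earlier generators. These subalgebras form a chain
\[ \F_p=B(k,0)\subset B(k,1)=B(k-1,0)\subset\dots\subset B(1,k)=B_k. \]
It therefore suffices to show, for $j+t\leq k$, that if $M$ is free over $C'=B(t,j)$
then it is free over $C=B(t,j+1)$. Put $z=\xi_t^{p^j}\in C^*$. Then $z^{p-1}\neq0=z^p$,
the dual of $C'$ is $C^*/(z)$, and $\dim C=p\dim C'$.

Set $y=x^{p^j}$, $w=x^{p^{j+t}}$ and $b=d/p^{j+t}\geq p-1$, so that
$w^b\neq0=w^{b+1}$. The $C^*$-coaction sends $y$ to $y+wz$ modulo $w^p$, and $w$ to $w$
modulo $w^{p+1}$. Hence
\[ y^iw^{b-i}\longmapsto(y+wz)^iw^{b-i}\qquad(0\leq i\leq p-1), \]
because the error terms are multiples of $w^{b-i+p}=0$. These $p$ distinct monomials
thus span a $C$-submodule $V'\subseteq\HH^*W$. It is generated by the monomial with
$i=p-1$, and $C'$ acts trivially on it. So, up to a shift, $V'$ is a quotient of
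$C\otimes_{C'}\F_p$. Both have dimension $p$, since $C$ is free over $C'$, and so they
are isomorphic.

It follows that $V'\otimes M\cong C\otimes_{C'}M$ is free over $C$. By
Lemma~\ref{lem:smith}, $M\otimes M$ is a summand of an iterated extension of modules
$V'\otimes L\otimes M$, so it is free over $C$ too. Finally, coevaluation and
evaluation exhibit $M$ as a summand of the free module $M\otimes M^*\otimes M$.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:power})]
By Proposition~\ref{prop:cp} we may apply Theorem~\ref{thm:precise}(2) with
\[ N=2d,\qquad D=2d(p-1)\binom{d+1}{2},\qquad v_p(\rank Y)=\binom d2. \]
This gives $\tors_p(\pi_n\Ss)=O(n/d+d^2+\log n)$, with an implied constant depending
only on $p$. For large $n$, choose $k$ so that $d=(p-1)p^k$ lies between $n^{1/3}$ and
$pn^{1/3}$.
\end{proof}

\begin{thebibliography}{DHS88}

\bibitem[Ada66]{Ada66} J.~F. Adams, \emph{A periodicity theorem in homological
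algebra}, Proc. Cambridge Philos. Soc. \textbf{62} (1966), 365--377.

\bibitem[BHS]{BHS} R.~Burklund, J.~Hahn and A.~Senger, \emph{On the boundaries of
highly connected, almost closed manifolds}, arXiv:1910.14116.

\bibitem[BP66]{BP66} E.~H. Brown and F.~P. Peterson, \emph{A spectrum whose $Z_p$
cohomology is the algebra of reduced $p$th powers}, Topology \textbf{5} (1966),
149--154.

\bibitem[Bur22]{Bur22} R.~Burklund, \emph{How big are the stable homotopy groups of
spheres?}, with an appendix joint with A.~Senger, arXiv:2203.00670.

\bibitem[DHS88]{DHS88} E.~S. Devinatz, M.~J. Hopkins and J.~H. Smith, \emph{Nilpotence
and stable homotopy theory I}, Ann. of Math. \textbf{128} (1988), 207--241.

\bibitem[DM89]{DM89} D.~M. Davis and M.~Mahowald, \emph{The image of the stable
$J$-homomorphism}, Topology \textbf{28} (1989), 39--58.

\bibitem[FH91]{FH91} W.~Fulton and J.~Harris, \emph{Representation theory: a first
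course}, Graduate Texts in Mathematics 129, Springer, 1991.

\bibitem[Gon00]{Gon00} J.~Gonz\'alez, \emph{A vanishing line in the
$BP\langle1\rangle$-Adams spectral sequence}, Topology \textbf{39} (2000), 1137--1153.

\bibitem[GW]{GW} I.~G\'alvez and S.~Whitehouse, \emph{Infinite sums of Adams operations
and cobordism}, arXiv:math/0406363.

\bibitem[HPS99]{HPS99} M.~J. Hopkins, J.~H. Palmieri and J.~H. Smith, \emph{Vanishing
lines in generalized Adams spectral sequences are generic}, Geom. Topol. \textbf{3}
(1999), 155--165.

\bibitem[HS98]{HS98} M.~J. Hopkins and J.~H. Smith, \emph{Nilpotence and stable
homotopy theory II}, Ann. of Math. \textbf{148} (1998), 1--49.

\bibitem[Liu63]{Liu63} A.~Liulevicius, \emph{Zeroes of the cohomology of the Steenrod
algebra}, Proc. Amer. Math. Soc. \textbf{14} (1963), 972--976.

\bibitem[Mat18]{Mat18} A.~Mathew, \emph{Examples of descent up to nilpotence},
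arXiv:1701.01528.

\bibitem[Mil58]{Mil58} J.~Milnor, \emph{The Steenrod algebra and its dual}, Ann. of
Math. \textbf{67} (1958), 150--171.

\bibitem[Mit85]{Mit85} S.~A. Mitchell, \emph{Finite complexes with $A(n)$-free
cohomology}, Topology \textbf{24} (1985), 227--246.

\bibitem[MM65]{MM65} J.~Milnor and J.~C. Moore, \emph{On the structure of Hopf
algebras}, Ann. of Math. \textbf{81} (1965), 211--264.

\bibitem[MW81]{MW81} H.~R. Miller and C.~Wilkerson, \emph{Vanishing lines for modules
over the Steenrod algebra}, J. Pure Appl. Algebra \textbf{22} (1981), 293--307.

\bibitem[PS94]{PS94} J.~H. Palmieri and H.~Sadofsky, \emph{Self-maps of spectra, a
theorem of J.~Smith, and Margolis' killing construction}, Math. Z. \textbf{215} (1994),
477--490.

\bibitem[Rav92]{Rav92} D.~C. Ravenel, \emph{Nilpotence and periodicity in stable
homotopy theory}, Annals of Mathematics Studies 128, Princeton University Press, 1992.
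Appendix C by J.~Smith.

\end{thebibliography}

\end{document}
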